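# Infinite trees of constant edge length in products of Cantor sets: the sharp thickness threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Put $d(\tau)=\log 2/\log(2+1/\tau)$. If Cantor sets $K_1,K_2\subset\mathbb R$ have Newhouse thicknesses satisfying $d(\tau_1)+d(\tau_2)>1$, then for every $t$ in some open interval, $K_1\times K_2$ contains every countable tree with all edges of length $t$. This can fail whenever $d(\tau_1)+d(\tau_2)<1$. For equal thicknesses, the threshold $1+\sqrt2$ of McDonald and Taylor is lowered to the optimal value $1/2$. We prove the same conclusion for every Ahlfors regular planar set of dimension greater than $1$. In particular, the distance set of such a set has nonempty interior.

## 1. Introduction

For $E\subset\mathbb R^2$ let $\Delta(E)=\{|x-y|:x,y\in E\}$. Let $\Delta_\infty(E)$ be the set of $t>0$ such that every countable tree can be mapped injectively into $E$ with adjacent vertices at distance $t$.

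A *gap* of a Cantor set $K\subset\mathbb R$ is a component of its complement. If $u$ is an endpoint of a bounded gap $G$, the *bridge* $B(u)$ runs from $u$, away from $G$, to the nearest gap of length at least $|G|$. The *thickness* of $K$ is $\tau(K)=\inf_u|B(u)|/|G|$.

### Previous results

McDonald and Taylor [MT2] proved that $\Delta_\infty(K_1\times K_2)$ has nonempty interior when the thicknesses $\tau_1\ge\tau_2$ satisfy the condition of Hunt, Kan and Yorke [HKY]:
$$\tau_1>\frac{\tau_2^2+3\tau_2+1}{\tau_2^2},\qquad \tau_2>\frac{(2\tau_1+1)^2}{\tau_1^3}.$$
They left open whether Newhouse's condition $\tau_1\tau_2>1$ suffices. That condition gives an interval of distances [ST], and an open set of edge-length vectors for each finite tree [MT1], but those lengths need not be equal.

For compact planar sets of Hausdorff dimension greater than $3/2$, Mattila and Sjölin [MS] showed that $\Delta(E)$ has nonempty interior. Under the same hypothesis, each finite chain [BIT] and each finite tree [IT] occurs with constant edge length, for an interval of lengths.

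At dimension greater than $1$, Liu [L] proved that $\Delta(E)$ has positive measure when the Hausdorff and packing dimensions agree. OpenAI [O] then obtained positive measure for all compact sets of dimension greater than $1$; see also [I+]. These results give neither an interval nor trees of constant edge length. To my knowledge, $3/2$ has remained the best dimension threshold for both conclusions, even for Ahlfors regular sets.

### New results

Put
$$d(\tau)=\frac{\log 2}{\log(2+1/\tau)},\qquad d(0)=0.$$

**Theorem 1.**

1. *If $K_1,K_2\subset\mathbb R$ are Cantor sets with $d(\tau(K_1))+d(\tau(K_2))>1$, then $\Delta_\infty(K_1\times K_2)$ has nonempty interior. Its interior is dense in $\Delta(K_1\times K_2)$.*
2. *If $\tau_1,\tau_2>0$ and $d(\tau_1)+d(\tau_2)<1$, there are Cantor sets with $\tau(K_i)\ge\tau_i$ and an integer $N$ such that no circle contains $N$ points of $K_1\times K_2$. Thus the star with $N$ leaves does not occur with any constant edge length.*

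Since $1+u<2^u$ for $u>1$, we have $d(\tau)>\tau/(1+\tau)$ for $\tau>0$. Hence $\tau_1\tau_2\ge1$ implies the hypothesis of part 1, which answers the question of [MT2]. The three conditions compare as follows.

| Condition | Equal thicknesses | Order of $\tau_1$ needed as $\tau_2\to0$ |
|---|---|---|
| Hunt–Kan–Yorke | $\tau>1+\sqrt2$ | $\tau_2^{-2}$ |
| Newhouse | $\tau>1$ | $\tau_2^{-1}$ |
| Theorem 1 | $\tau>1/2$ | $\log(1/\tau_2)$ |

Part 1 follows from a theorem that needs no product structure. Say that a compact set $E$ satisfies $(\mathrm H_s)$ if $\mathcal H^s(E)>0$ and $E$ can be covered by $O(r^{-s})$ discs of radius $r$ for all $0<r<1$. Every compact Ahlfors $s$-regular set satisfies $(\mathrm H_s)$.

**Theorem 2.** *Let $s>1$, and let $E_1,E_2\subset\mathbb R^2$, possibly equal, satisfy $(\mathrm H_s)$. There is a nonempty open interval $I\subset\{|x-y|:x\in E_1,\ y\in E_2\}$ such that, for every $t\in I$, some nonempty Borel set $V\subset E_1\cup E_2$ satisfies*
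$$\dim_H\{y\in V:|x-y|=t\}\ge s-1\qquad\text{for every }x\in V.$$
*Consequently $I\subset\Delta_\infty(E_1\cup E_2)$.*

Applying this to small pieces shows that the distance set of a compact Ahlfors regular planar set of dimension greater than $1$ is the closure of its interior. Theorem 2 fails for $s=1$, as a line segment shows.

We do not decide the critical case $d(\tau_1)+d(\tau_2)=1$. Also, under their stronger hypothesis, McDonald and Taylor identify specific admissible lengths, whereas our intervals are not explicit.

### Method

For fixed $t$, we repeatedly thin out the pairs at distance nearly $t$. Little mass is lost if small pieces of the measure have smooth projections in the directions of the surviving pairs. Smoothness holds when those directions branch at most scales. Smoothness in turn forces the directions to branch at later scales, so the process sustains itself. We average in $t$ during finitely many stages, after which the estimates are uniform in $t$.

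Orponen and Shmerkin [OS] and Cohen, Shmerkin, Wang and Zakharov [CSWZ] proved projection theorems for dimension under related branching hypotheses. We need a quantitative $L^1$ smoothing estimate and prove it directly. Smoothing in $L^1$ also appears in [ARW, JS]. Our scale-by-scale cancellation is inspired by Dolgopyat's method as used by Dyatlov and Jin [DJ]. Discarding bad pairs is in the spirit of [GIOW, L]. None of these results is used in the proofs.

## 2. Setup

Sections 2–6 prove Theorem 2. Fix
$$\varepsilon=\frac{s-1}{6},\qquad \alpha=\frac{\varepsilon}{20},\qquad \gamma=\frac{\alpha(s-1)}8 .$$

Let $\mathcal D_j$ be the half-open dyadic squares of side $2^{-j}$, said to have *level* $j$. Write $S_j(x)$ for the one containing $x$, and $c_S$ for the centre of $S$. For a measure $\rho$, let $\|\rho\|$ be its mass, let $\rho^S=\rho|_S/\rho(S)$, and let $\rho_\theta$ be its image under $x\mapsto\theta\cdot x$.

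Frostman's lemma gives nonzero $s$-Frostman measures on $E_1$ and $E_2$. Restrict them to two separated dyadic squares and rescale. We obtain $X,Y\in\mathcal D_0$ at distance at least $1$, and a measure $\mu_0$ on $(E_1\cap X)\cup(E_2\cap Y)$ charging both squares. For some $A\ge1$ and all $j\ge0$,
$$\mu_0(S)\le A2^{-js}\quad(S\in\mathcal D_j),\qquad \#\{S\in\mathcal D_j:\mu_0(S)>0\}\le A2^{js}.\tag{1}$$
Constants $C,c>0$, and the meaning of "large", may depend on these data. Definitions and statements made for $(X,Y)$ are also used with $X$ and $Y$ interchanged.

The direction $\theta(x,y)=(x-y)/|x-y|$ is $1$-Lipschitz in each variable on $X\times Y$. For $x\in X$, a finite measure $\rho$ on $Y$, and $S\in\mathcal D_j$, define
$$\operatorname{sp}_x(\rho,S)=2^j\Big(\iint|\theta(x,y)-\theta(x,y')|^2\,d\rho^S(y)\,d\rho^S(y')\Big)^{1/2},$$
with value $0$ if $\rho(S)=0$. If $\rho^S$ and $\tilde\rho^S$ agree on $\mathcal D_n$, where $n\ge j$, then
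$$|\operatorname{sp}_x(\rho,S)-\operatorname{sp}_{x'}(\tilde\rho,S)|\le C(2^{j-n}+|x-x'|).\tag{2}$$
To see this, move $y,y'$ to the centres of their level-$n$ squares and use the boundedness of the mixed second derivatives of $\theta$.

For $j\ge1$, call $S\in\mathcal D_j$ *split* for $(\rho,x)$ if $\operatorname{sp}_x(\rho,S)\ge j^{-\alpha}$. Let $G_m(\rho,x)$ be the set of $y\in Y$ for which at least $(1-2\varepsilon)m$ of the squares $S_1(y),\dots,S_m(y)$ are split. It is a union of level-$m$ squares.

**Lemma 3.** *There are $m_0$ and a restriction $\mu$ of $\mu_0$, charging both $X$ and $Y$, such that $\mu|_Y$ is carried by $G_m(\mu_0|_Y,x)$ for all $x\in X$ and $m\ge m_0$. The same holds with $X,Y$ interchanged.*

*Proof.* Call $S\in\mathcal D_j$ light if $\mu_0(S)<j^{-\gamma}2^{-js}$. By (1), the light squares of level $j$ have total mass at most $Aj^{-\gamma}$. Thus $\sum_j j^{-1}\mathbf 1[S_j(y)\text{ is light}]$ is finite almost everywhere. By Kronecker's lemma, the proportion of light squares among $S_1(y),\dots,S_m(y)$ tends to $0$ almost everywhere. By Egorov's theorem, the convergence is uniform on a set meeting both $X$ and $Y$ in positive measure. Restrict $\mu_0$ to that set.

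It remains to check that a non-light square $S\subset Y$ of large level $j$ is split. Given $y\in S$, the points $y'\in S$ with $|\theta(x,y')-\theta(x,y)|\le2j^{-\alpha}2^{-j}$ lie in a strip of width $Cj^{-\alpha}2^{-j}$. Covering them by $Cj^\alpha$ squares of that size bounds their mass by $Cj^{-\alpha(s-1)}2^{-js}\le\mu_0(S)/2$. Hence $S$ is split. ∎

We fix this $\mu$. It also satisfies (1).

## 3. Smoothing of projections

The *spectrum* of a function is the support of its Fourier transform, with $e^{i\xi z}$ having frequency $\xi$. Fix a Schwartz function $\phi$ on $\mathbb R$ with $\hat\phi=1$ on $[-1,1]$ and spectrum in $[-2,2]$. Put $\phi_m=2^m\phi(2^m\cdot)$ and $\psi_m=\phi_m-\phi_{m-1}$.

**Proposition 4.** *Let $\sigma$ be a measure on $[0,1)^2$ with $\sigma(S)\le A2^{-js}$ for all $j\ge0$ and $S\in\mathcal D_j$. For every $x_0\in X$, every finite measure $\rho$ on $Y$, and every $m\ge1$,*
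$$\int_{G_m(\rho,x_0)}\|\psi_m*\sigma_{\theta(x_0,y)}\|_1\,d\rho(y)\le C2^{-\sqrt m}\|\rho\|.$$

*Proof.* We may assume that $\|\rho\|=1$ and that $m$ is large. Write $\theta(y)=\theta(x_0,y)$ and $G_m=G_m(\rho,x_0)$. Choose the integer $b$ so that $M=2^b$ lies in $[m^{1/10},2m^{1/10})$, and set
$$R=2^m,\qquad q=M^3.$$
All constants below are independent of $M$ and $q$.

**Step 1: duality.** Let $\tilde\sigma$ be the image of $\sigma$ under dilation by $R$, so that $\|\psi_m*\sigma_\theta\|_1=\|\psi_0*\tilde\sigma_\theta\|_1$. A smooth partition of unity in frequency writes $\psi_0$ as a sum of $O(M)$ functions $\Psi$. Each has $\|\Psi\|_1\le C$ and spectrum in an interval of length $2/M$. For each of them,
$$\|\Psi*\tilde\sigma_{\theta(y)}\|_1=\int h_y(\theta(y)\cdot x)\,d\tilde\sigma(x),$$
where $h_y$ is the convolution of $\Psi(-\,\cdot)$ with the conjugate sign of $\Psi*\tilde\sigma_{\theta(y)}$.

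Since $q<8m^{3/10}$, we have $MR^{-\varepsilon/q}\le C2^{-\sqrt m}$. It therefore suffices to prove
$$\int\Big|\int h_y(\theta(y)\cdot x)\,d\rho(y)\Big|\,d\tilde\sigma(x)\le CR^{-\varepsilon/q}.\tag{3}$$
Here $|h_y|\le1$, $h_y=0$ for $y\notin G_m$, and all $h_y$ have spectrum in $[\xi-1/M,\xi+1/M]$ for one $\xi$ with $1/3\le|\xi|\le3$.

Fix a Schwartz function $\chi$ on $\mathbb R^2$ with spectrum in the unit disc, $|\chi|\le1$, and $|\chi|\ge c$ on $[0,1]^2$. For $S\in\mathcal D_j$ with $\rho(S)>0$, put $\theta_S=\theta(c_S)$ and define
$$g_S(x)=\chi(x/R)\int h_y(\theta(y)\cdot x)\,d\rho^S(y),\qquad |w|_S=|w\cdot\theta_S|+M2^{-j}|w|,$$
$$g_S^*(x)=\sup_w\frac{|g_S(x+w)|}{(1+|w|_S)^{3/q}},\qquad \mathcal E(S)=\int_{\mathbb R^2}(g_S^*)^q.$$
The triangle inequality gives
$$g_S^*(x+w)^q\le(1+|w|_S)^3g_S^*(x)^q.\tag{4}$$

If $S'$ is a child of $S$, then $|\theta_{S'}-\theta_S|\le2^{-j}$, so $|w|_{S'}\le|w|_S$. Hence $g_S^*\le\sum_{S'}\rho^S(S')g_{S'}^*$. By Jensen's inequality,
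$$\mathcal E(S)\le\sum_{S'\in\mathcal D_{j+1}}\rho^S(S')\,\mathcal E(S').\tag{5}$$

**Step 2: a gain at split squares.** Suppose $S\in\mathcal D_j$ is split and $b\le j\le m-b$. Let $S_i$ be its descendants of level $j+b$ with $p_i=\rho^S(S_i)>0$, and write $g_i=g_{S_i}$, so that $g_S=\sum p_ig_i$. We claim that
$$\mathcal E(S)\le\frac{Cm^\alpha}{M}\sum_ip_i\,\mathcal E(S_i).\tag{6}$$

Use the coordinates $(z,u)\mapsto z\theta_S+2^ju\theta_S^\perp$ throughout this step. The Jacobian is common to both sides of (6), and we omit it. For $w=(z,u)$,
$$|w|_S\ge|z|+M|u|,\qquad |w|_{S_i}\le3(|z|+|u|).\tag{7}$$

Put $v(y)=2^j\theta(y)\cdot\theta_S^\perp$ and $v_i=v(c_{S_i})$. Then $|v|\le1$ on $S$ and $v=v_i+O(1/M)$ on $S_i$. Since $\theta(S)$ is a short arc containing $\theta_S$, we also have $|v(y)-v(y')|\ge2^{j-1}|\theta(y)-\theta(y')|$ on $S$. As $S$ is split,
$$\Big(\sum_{i,i'}p_ip_{i'}|v_i-v_{i'}|^2\Big)^{1/2}\ge\tfrac12m^{-\alpha}-\frac CM\ge\tfrac14m^{-\alpha}.\tag{8}$$

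Both $2^{-j}$ and $2^j/R$ are at most $1/M$. So in the new coordinates, the spectrum of $g_i$ lies within $C/M$ of $(\xi,\xi v_i)$. Write $g_i=e^{\mathrm i\xi(z+v_iu)}a_i$. Then $a_i$ is reproduced by convolution with a fixed Schwartz kernel dilated to scale $M$. Differentiating the kernel and using (7) gives
$$|\nabla a_i|\le CM^{-1+3/q}g_i^*\le CM^{-1}g_i^*.\tag{9}$$

Tile the $(z,u)$-plane by squares $W$ of side $1/2$, and put
$$B_W=\Big(\sum_ip_i\sup_W(g_i^*)^q\Big)^{1/q}.$$
By (4) and (7), $\sum_WB_W^q\le C\sum_ip_i\mathcal E(S_i)$.

Call $x\in W$ a *peak* if $|g_S(x)|>(1-M^{-2})B_W$. At a peak,
$$\sum_ip_i|g_i(x)-g_S(x)|^2=\sum_ip_i|g_i(x)|^2-|g_S(x)|^2\le2M^{-2}B_W^2.$$
Suppose $x$ and $x'=x+(z,u)$ are peaks in $W$. By (9),
$$g_i(x')=e^{\mathrm i\xi(z+v_iu)}g_i(x)+O\big(M^{-1}\sup\nolimits_Wg_i^*\big).$$
Combining the last two displays yields
$$\Big(\sum_ip_i\big|g_S(x')-e^{\mathrm i\xi(z+v_iu)}g_S(x)\big|^2\Big)^{1/2}\le CB_W/M.$$
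Since $|g_S(x)|>B_W/2$, it follows that
$$\sum_{i,i'}p_ip_{i'}\big|e^{\mathrm i\xi(v_i-v_{i'})u}-1\big|^2\le CM^{-2}.$$
The angles here have absolute value at most $3<\pi$. So (8) gives $|u|\le Cm^\alpha/M$.

Cut $W$ into $M$ rectangles $T$ of width $1/(2M)$ in the $u$ variable. At most $Cm^\alpha$ of them contain a peak, and on those $|g_S|\le B_W$. On the others, $|g_S|^q\le(1-M^{-2})^qB_W^q\le e^{-M}B_W^q$. Therefore
$$\sum_{T\subset W}\sup_T|g_S|^q\le Cm^\alpha B_W^q.$$
Finally, (7) gives
$$g_S^*(z,u)^q\le\sum_T\sup_T|g_S|^q\cdot\sup_{(z',u')\in T}(1+|z-z'|+M|u-u'|)^{-3}.$$
The last supremum has integral at most $C/M$. This proves (6).

**Step 3: iteration.** For large $m$, the factor in (6) is at most $M^{-(1-\varepsilon)}$. Starting from $Y$, apply (6) whenever it is available and (5) otherwise, until level $m$ is reached.

Only terminal squares inside $G_m$ contribute. Along the path to such a square, (5) is used at most $2\varepsilon m+2b\le3\varepsilon m$ times. The accumulated gain is therefore at most $R^{-(1-\varepsilon)(1-3\varepsilon)}\le R^{-1+4\varepsilon}$.

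At level $m$ we have $|w|_S\ge|w|/R$ and $|g_S(x)|^q\le|\chi(x/R)|$. Hence $g_S^*(x)^q\le C(1+|x|/R)^{-3}$ and $\mathcal E(S)\le CR^2$. Thus $\mathcal E(Y)\le CR^{1+4\varepsilon}$.

Unit dyadic squares have $\tilde\sigma$-mass at most $AR^{-s}$. Using (4) and $s=1+6\varepsilon$,
$$\int|g_Y|^q\,d\tilde\sigma\le AR^{-s}\sum_{Q\in\mathcal D_0}\sup_Q|g_Y|^q\le CM^3R^{-s}\mathcal E(Y)\le R^{-\varepsilon}.$$
Hölder's inequality and the lower bound on $|\chi|$ give (3). ∎

## 4. Flat points

For large $k$ put
$$n_k=\lfloor2^{\sqrt k}\rfloor,\quad r_k=2^{-n_k},\quad \delta_k=r_{k+2},\quad \lambda_k=n_k^\gamma,\quad m_k=\lfloor\tfrac12\log_2\lambda_k\rfloor.$$
We use the following facts freely.

* We have $n_{k+1}/n_k\to1$. Hence $r_{k+i}=r_k^{1+o(1)}$ for fixed $i$, and $r_{k-3}^2\le r_{k+4}$.
* We have $n_{k+1}-n_k\ge\sqrt{n_k}$. Hence $r_{k+1}/r_k$ decays faster than every power of $1/n_k$.
* The sequence $n_k$ grows faster than every power of $k$, and $m_k\sim\gamma\sqrt k/2$.

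Write $[x]_k$ for the centre of $S_{n_k}(x)$. Define the coarse direction
$$\vartheta_k(x,y)=\theta([x]_{k-3},[y]_{k-3}).$$

Let $S\in\mathcal D_j$ with $n_k\le j\le n_{k+1}$, and let $\theta$ be a unit vector. A point $x\in S$ is *$k$-flat in $(S,\theta)$* if there is $D\in[\lambda_k^{-1},A\lambda_k]$ such that
$$\left|\frac{\mu\{x'\in S:\theta\cdot x'\in I\}}{D\,2^{-j(s-1)}|I|}-1\right|\le k^{-3}\tag{10}$$
for every interval $I$ with $\delta_{k+1}/2\le|I|\le2\delta_k$ and $\operatorname{dist}(\theta\cdot x,I)\le|I|$.

**Lemma 5.** *For large $k$ and all such $S,\theta$, there are Borel sets $Z_k(S,\theta)\subset S$ with the following properties.*

1. *Every point of $S\setminus Z_k(S,\theta)$ is $k$-flat in $(S,\theta)$.*
2. *Suppose $S\subset X$, that $\nu\le\rho$ are finite measures on $Y$, and that $\nu$ is carried by $G_m(\rho,c_S)$ for every $m_k<m\le n_k/2$. Then*
$$\int\mu\big(Z_k(S,\vartheta_k(c_S,y))\big)\,d\nu(y)\le Ck^{-2}2^{-js}\|\rho\|.$$

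*Proof.* Rescale $S$ to $[0,1)^2$, and let $\sigma$ be the image of $2^{js}\mu|_S$. It satisfies the hypothesis of Proposition 4. The intervals in (10) become intervals with lengths in $[r_k^{1/5},1/n_k]$.

Put $\lambda=\lambda_k$, $h=r_k^{1/4}$, $N=\lfloor n_k/2\rfloor$, and
$$F=\sigma_\theta*\tfrac1{2h}\mathbf 1_{[-h,h]},\qquad F_0=\sigma_\theta*\tfrac\lambda2e^{-\lambda|\cdot|}.$$
Then $F_0\le A\lambda$ and $F_0(z')\le e^{\lambda|z-z'|}F_0(z)$.

The difference $\omega$ of the two kernels has integral zero, first absolute moment at most $C/\lambda$, and variation at most $C/h$. Consequently
$$\|\omega*\phi_{m_k}\|_1\le C2^{m_k}/\lambda,\qquad \|\omega-\omega*\phi_N\|_1\le C2^{-N}/h.$$
Both bounds are at most $C\lambda^{-1/2}$. Telescoping gives
$$\|F-F_0\|_1\le C\lambda^{-1/2}+2\sum_{m_k<m\le N}\|\psi_m*\sigma_\theta\|_1.$$

Let $O$ be the union of all bounded open intervals $J$ with $\int_J|F-F_0|>k^{-4}\int_JF$. Each compact subset of $O$ has a finite cover by such intervals with overlap at most two. So $\int_OF\le2k^4\|F-F_0\|_1$. For $O'=\{z\in(-3,3):F_0(z)<2/\lambda\}$ we have $\int_{O'}F\le12/\lambda+\|F-F_0\|_1$.

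Let $Z_k(S,\theta)$ consist of the points whose rescaled projection $z$ satisfies $[z-h,z+h]\subset O$ or $[z-h,z+h]\subset O'$. By the definition of $F$,
$$2^{js}\mu(Z_k(S,\theta))\le\int_OF+\int_{O'}F\le Ck^4\Big(\lambda^{-1/2}+\sum_{m_k<m\le N}\|\psi_m*\sigma_\theta\|_1\Big).\tag{11}$$

*Part 1.* Take a point outside $Z_k(S,\theta)$, with rescaled projection $z$, and set $D=F_0(z)$. Then $A\lambda\ge D\ge2e^{-\lambda h}/\lambda\ge1/\lambda$.

For a rescaled interval $I$ from (10), put $J=(z-3|I|,z+3|I|)$. On $J$ we have $F_0=(1+O(k^{-4}))D$. Since $J\not\subset O$,
$$\int_J|F-F_0|\le k^{-4}\int_JF,\qquad\text{and hence}\qquad\int_J|F-F_0|\le Ck^{-4}D|I|.$$
Let $I^-,I^+\subset J$ be obtained by shrinking and enlarging $I$ by $2h$ at each end. Then $\int_{I^-}F\le\sigma_\theta(I)\le\int_{I^+}F$. As $h/|I|\le k^{-4}$, we get $\sigma_\theta(I)=(1+O(k^{-4}))D|I|$. This gives (10).

*Part 2.* We have $\|\psi_m*(\sigma_\theta-\sigma_{\theta'})\|_1\le C2^m|\theta-\theta'|$. Replacing $\vartheta_k(c_S,y)$ by $\theta(c_S,y)$ therefore changes the sum in (11) by at most $C2^Nr_{k-3}\le\lambda^{-1/2}$. By Proposition 4, the integral in part 2 is at most
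$$C2^{-js}\|\rho\|\,k^4\Big(\lambda_k^{-1/2}+\sum_{m>m_k}2^{-\sqrt m}\Big).$$
The bracket decays faster than every power of $1/k$. ∎

For $n_k\le j\le n_{k+1}$, let $\mathcal Z_{k,j}$ be the set of $(x,y)\in X\times Y$ such that
$$x\in Z_k(S_j(x),\vartheta_k(x,y))\quad\text{or}\quad y\in Z_k(S_j(y),\vartheta_k(y,x)).$$
By Lemma 3, part 2 applies with $\nu=\mu|_Y$ and $\rho=\mu_0|_Y$, and symmetrically. Summing over the at most $A2^{js}$ squares of positive measure gives
$$(\mu\times\mu)(\mathcal Z_{k,j})\le Ck^{-2}.\tag{12}$$

## 5. Pairs at a prescribed distance

Fix $t\in\mathbb R$ and a large starting index $k_1$. The constants $C$ in this section depend on neither.

### Plates and blocks

Let $Q\subset X$ and $Q'\subset Y$ have level $n_k$, and put $\theta=\theta(c_Q,c_{Q'})$. Each half-open dyadic interval $I$ of length $\delta_k$ defines two *plates* of the pair $(Q,Q')$:
$$P=\{x\in Q:\theta\cdot[x]_{k+3}\in I\},\qquad P'=\{y\in Q':\theta\cdot[y]_{k+3}+t\in I\}.$$
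A nonempty product $P\times P'$ is a *$k$-block*. Blocks have three basic properties.

**(B1)** The $k$-blocks are disjoint, and each is a union of products of level-$n_{k+3}$ squares. On a $k$-block, $\big||x-y|-t\big|\le2\delta_k$, because $\theta\cdot(x-y)=|x-y|+O(r_k^2)$.

**(B2)** For each $(x,y)\in X\times Y$, the set of $t$ for which $(x,y)$ lies in a $k$-block is an interval of length $\delta_k$.

**(B3)** Let $\vartheta$ be the constant value of $\vartheta_k$ on $Q\times Q'$. If $S$ has level $j\in[n_k,n_{k+1}]$, and $x\in P\cap S$ is $k$-flat in $(S,\vartheta)$ with constant $D$, then
$$\mu(P\cap S)=(1+O(k^{-3}))D\,2^{-j(s-1)}\delta_k.$$
If also $j=n_{k+1}$ and $x$ lies in a plate $p$ of a level-$n_{k+1}$ pair $(S,S')$ with $S'\subset Q'$, then
$$\mu(p)=(1+O(k^{-3}))D\,2^{-j(s-1)}\delta_{k+1}.$$

To prove (B3), note that $|\theta-\vartheta|\le Cr_{k-3}$. So for $w\in Q$,
$$\theta\cdot[w]_{k+3}=\vartheta\cdot w+\text{const}+O(r_{k+3}).$$
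Within $Q$, the plate $P$ thus lies between two strips normal to $\vartheta$ of widths $\delta_k\pm Cr_{k+3}$. Apply (10) to both. The same argument applies to $p$, with widths $\delta_{k+1}\pm Cr_{k+4}$. It also applies to plates in $Y$, with $-\vartheta$.

### Pruning

Put $\ell_k=\lfloor\frac\alpha2\log_2n_k\rfloor$, and let $J_k$ be the set of integers in $[n_k,\,n_{k+1}-3\ell_k]$.

Given a $k$-block $P\times P'\subset Q\times Q'$, call a square $S\subset Q'$ of level $j\in J_k$ *narrow* if
$$\operatorname{sp}_{c_Q}(\mu|_{P'},S)<2j^{-\alpha}.$$
Call a square $U'\subset Q'$ of level $n_{k+1}$ *acceptable* if at least $(1-\varepsilon)(n_{k+1}-n_k)$ of its ancestors with levels in $J_k$ are not narrow. Define these notions symmetrically in $Q$.

All $k_1$-blocks are *alive*. For $k\ge k_1$, a $(k+1)$-block $p\times p'$ of a pair $(U,U')$ is alive if it lies in an alive $k$-block $P\times P'$ and the following hold.

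* **(R1)** $0<\mu(p)/\delta_{k+1}\le(1+k^{-2})\,\mu(P\cap U)/\delta_k$, and likewise for $p',P',U'$.
* **(R2)** $\mu(p),\mu(p')\le2A\lambda_k\,r_{k+1}^{s-1}\,\delta_{k+1}$.
* **(R3)** $U$ and $U'$ are acceptable for $P\times P'$.

Let $\Omega_k$ be the union of the alive $k$-blocks. These sets decrease with $k$. Define
$$\pi_k=\delta_k^{-1}(\mu\times\mu)|_{\Omega_k},\qquad \nu_{k,x}=\delta_k^{-1}\mu|_{\{y:(x,y)\in\Omega_k\}}.$$
A point $x\in U$ lies in exactly one plate of the pair $(U,U')$. Hence (R1) gives
$$\nu_{k+1,x}(U')\le(1+k^{-2})\,\nu_{k,x}(U')\qquad(U'\in\mathcal D_{n_{k+1}}).\tag{13}$$
Since $k_1$ is large, it follows that
$$\nu_{k,x}(Q')\le2\nu_{i,x}(Q')\qquad(k\ge i\ge k_1,\ Q'\in\mathcal D_{n_i}).\tag{14}$$

The loss of mass at stage $k$ is controlled by
$$e_k(t)=\pi_k(\mathcal Z_{k,n_{k+1}})+\frac1{n_{k+1}-n_k}\sum_{j=n_k}^{n_{k+1}}\pi_k(\mathcal Z_{k,j}).$$

**Lemma 6.** *For $k\ge k_1$, we have $\|\pi_{k+1}\|\ge(1-Ck^{-2})\|\pi_k\|-Ce_k(t)$.*

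*Proof.* Fix an alive $k$-block $P\times P'$, with $Q,Q',I,\theta,\vartheta$ as above. Call $x\in P$ *$j$-bad* if $x\in Z_k(S_j(x),\vartheta)$. Call $y\in P'$ *$j$-bad* if $y\in Z_k(S_j(y),-\vartheta)$. A pair in the block with a $j$-bad coordinate lies in $\mathcal Z_{k,j}$.

Partition the block into *pieces* $(P\cap U)\times(P'\cap U')$, where $U,U'$ have level $n_{k+1}$.

**Step 1: most pieces satisfy (R3).** Write $\ell=\ell_k$. Let $S\subset Q'$ have level $j\in J_k$ and $\mu(P'\cap S)>0$. Suppose that at least half of this mass lies on the set $W$ of points of $P'\cap S$ that are neither $j$-bad nor $(j+\ell)$-bad. We show that $S$ is not narrow.

By (B3), each level-$(j+\ell)$ square meeting $W$ carries at most a proportion
$$4A\lambda_k^2\,2^{-\ell(s-1)}\le Cn_k^{-2\gamma}$$
of $\mu(P'\cap S)$. So two independent $\mu$-random points $y,y'$ of $P'\cap S$ satisfy $|y-y'|\ge2^{-j-\ell}$ with probability at least $1/8$.

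For such points, $|\theta\cdot(y-y')|\le2\delta_k=o(|y-y'|)$, while $|\theta(c_Q,y)-\theta|\le r_k$. Thus $y'$ is at distance at least $|y-y'|/2$ from the line through $c_Q$ and $y$. It follows that $|\theta(c_Q,y)-\theta(c_Q,y')|\ge c2^{-j-\ell}$. Hence
$$\operatorname{sp}_{c_Q}(\mu|_{P'},S)\ge c2^{-\ell}\ge cn_k^{-\alpha/2}\ge2j^{-\alpha},$$
as required.

The narrow squares of level $j$ therefore carry at most twice the $\mu|_{P'}$-mass of the points that are $j$-bad or $(j+\ell)$-bad. An unacceptable square has at least $\frac\varepsilon2(n_{k+1}-n_k)$ narrow ancestors. Apply Markov's inequality, argue symmetrically in $Q$, and sum over the alive blocks. The pieces failing (R3) have total $\pi_k$-mass at most $Ce_k(t)$.

**Step 2: refining a piece.** Suppose that $U,U'$ are acceptable and that $a=\mu(P\cap U)$ and $a'=\mu(P'\cap U')$ are positive. Let $b,b'$ be the proportions of these masses that are $n_{k+1}$-bad. Put
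$$L=\delta_k/\delta_{k+1},\qquad\theta'=\theta(c_U,c_{U'}),\qquad\zeta=(\theta'-\theta)\cdot c_U.$$
We have $|\theta'-\theta|\le Cr_k$ and
$$(\theta'-\theta)\cdot(c_U-c_{U'})=|c_U-c_{U'}|(1-\theta\cdot\theta')=O(r_k^2).$$
So the same shift $\zeta$ works on both squares:
$$\theta'\cdot[w]_{k+4}=\theta\cdot[w]_{k+3}+\zeta+O(\delta_{k+1})\qquad(w\in U\cup U').$$

Let $\mathcal I$ be the family of dyadic intervals of length $\delta_{k+1}$ whose $C\delta_{k+1}$-neighbourhood lies in $I+\zeta$. Then $\#\mathcal I\le L$. The plates $p,p'$ of $(U,U')$ given by a member of $\mathcal I$ satisfy $p\subset P$ and $p'\subset P'$. Only $O(1)$ other plates of $(U,U')$ meet $P$ or $P'$.

Call a plate $p\subset U$ *good* if it contains a point of $P$ that is not $n_{k+1}$-bad. By (B3), a good plate has
$$\mu(p)=(1+O(k^{-3}))\,a/L$$
and satisfies its conditions in (R1) and (R2). Good plates cover mass at least $(1-b)a$. Since $L\ge k^3$, at least $L(1-b-Ck^{-3})$ members of $\mathcal I$ give a good $p$. The same holds for $p'$, with $b'$.

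Thus at least $L(1-b-b'-Ck^{-3})$ members of $\mathcal I$ give two good plates, and hence an alive block. Each such block has $\pi_{k+1}$-mass $(1+O(k^{-3}))aa'/(L\delta_k)$. Their total mass is at least
$$(1-b-b'-Ck^{-3})\,aa'/\delta_k.$$
Here $aa'/\delta_k$ is the $\pi_k$-mass of the piece. The sum of $(b+b')aa'/\delta_k$ over all pieces of all alive blocks is at most $2\pi_k(\mathcal Z_{k,n_{k+1}})$. Together with Step 1, this proves the lemma. ∎

The second bound in the next lemma is what produces an interval of distances.

**Lemma 7.**

1. *For $k\ge k_1$, we have $\int_{\mathbb R}e_k(t)\,dt\le Ck^{-2}$.*
2. *There is $k_2$, depending on $k_1$ but not on $t$, such that $e_k(t)\le C\delta_{k_1}^{-1}k^{-2}$ for all $k\ge k_2$ and all $t$.*

*Proof.* By (B2), $\int\pi_k(\mathcal Z_{k,j})\,dt\le(\mu\times\mu)(\mathcal Z_{k,j})$. So part 1 follows from (12).

For part 2, fix $t$ and $x\in X$, and write $\nu_i=\nu_{i,x}$. Later pruning could destroy the splitting of $\nu_i$, so we build larger measures that retain it.

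Set $\rho_{k_1}=\nu_{k_1}$. To obtain $\rho_{i+1}$ from $\rho_i$, consider each $U'\in\mathcal D_{n_{i+1}}$ with $\nu_{i+1}(U')>0$. Replace $\rho_i|_{U'}$ by the multiple of $\nu_{i+1}|_{U'}$ with the same mass. Leave $\rho_i$ unchanged elsewhere. Then:

* **(a)** For $i'\ge i$, the measures $\rho_{i'}$ and $\rho_i$ agree on $\mathcal D_{n_{i+1}}$. In particular, $\|\rho_i\|=\|\nu_{k_1}\|\le A/\delta_{k_1}$.
* **(b)** By (13) and induction, $\nu_i\le\prod_{k_1\le l<i}(1+l^{-2})\,\rho_i\le2\rho_i$.
* **(c)** If $Q'\in\mathcal D_{n_i}$ and $\nu_i(Q')>0$, then $\rho_i|_{Q'}$ is a positive multiple of $\nu_i|_{Q'}$.

Put $\rho=\rho_{k-3}$, and suppose $(x,y)\in\Omega_{k-3}$. For $k_1\le i<k-3$, let $P\times P'\subset Q\times Q'$ be the $i$-block containing $(x,y)$. Then $\nu_i|_{Q'}=\delta_i^{-1}\mu|_{P'}$, which is nonzero by (R1). By (a) and (c), $\rho$ is proportional to $\mu|_{P'}$ on the level-$n_{i+1}$ subsquares of $Q'$.

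If $j\in J_i$ and $S_j(y)$ is not narrow, then (2) gives
$$\operatorname{sp}_x(\rho,S_j(y))\ge2j^{-\alpha}-C(2^{-3\ell_i}+r_i)\ge j^{-\alpha},$$
because $2^{-3\ell_i}\le8n_i^{-3\alpha/2}$. By (R3), the square $S_j(y)$ is therefore split for $(\rho,x)$ for at least $(1-\varepsilon)(n_{i+1}-n_i)$ levels $j\in[n_i,n_{i+1})$.

Now let $m_k<m\le n_k/2$, with $k$ large in terms of $k_1$. Choose $i$ with $n_i\le m<n_{i+1}$. Then $k_1\le i<k-3$. The number of split squares among $S_1(y),\dots,S_m(y)$ is at least
$$(1-\varepsilon)(n_i-n_{k_1})\ge(1-2\varepsilon)m,$$
since $m_k\to\infty$ and $n_{i+1}/n_i\to1$. Thus $\frac12\nu_{k-3,x}\le\rho$, and $\nu_{k-3,x}$ is carried by $G_m(\rho,x)$ for all these $m$.

Let $S\subset X$ have level $j\in[n_k,n_{k+1}]$. By (B1), $\nu_{k-3,x}=\nu_{k-3,c_S}$ for all $x\in S$. Also, $\vartheta_k$ is constant on $S\times Q'$ for each $Q'\in\mathcal D_{n_{k-3}}$. Hence (14) and Lemma 5 give
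$$\begin{aligned}\pi_k\{(x,y):x\in Z_k(S,\vartheta_k(x,y))\}&\le2\int\mu\big(Z_k(S,\vartheta_k(c_S,y))\big)\,d\nu_{k-3,c_S}(y)\\&\le C\delta_{k_1}^{-1}k^{-2}2^{-js}.\end{aligned}$$
Sum over $S$ using (1), and argue symmetrically in $Y$. This gives $\pi_k(\mathcal Z_{k,j})\le C\delta_{k_1}^{-1}k^{-2}$, which proves part 2. ∎

## 6. Proof of Theorem 2

**Choice of the interval.** Write $M_k(t)=\|\pi_k\|$. By (B1), all these functions vanish outside a fixed interval $[0,H]$.

Each $M_k$ is a step function with finitely many steps. Indeed, the construction through stage $k$ depends on $t$ only through which dyadic intervals contain finitely many numbers of the form $\theta\cdot[y]_{l+3}+t$.

By (B2), $\int M_{k_1}\,dt=c_0:=\mu(X)\mu(Y)$. For large $k_1$, iterating Lemma 6 gives
$$M_k(t)\ge\tfrac12M_i(t)-C\sum_{l\ge i}e_l(t)\qquad(k\ge i\ge k_1).\tag{15}$$
By Lemma 7(1), we can fix $k_1$ so large that $\int M_i\,dt\ge c_0/4$ for every $i\ge k_1$. Put $c_1=c_0/(4H)$.

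By Lemma 7(2), we can next fix $i\ge k_2$ so large that $C\sum_{l\ge i}e_l(t)\le c_1/4$ for every $t$. Since $M_i$ is a step function, $M_i\ge c_1$ on some nonempty open interval $I$. By (15),
$$M_k(t)\ge c_1/4\qquad(t\in I,\ k\ge i).$$

**The limit measure.** Fix $t\in I$. By (14), the masses $\|\pi_k\|$ are also bounded above. So a subsequence of $(\pi_k)$ converges weakly to a nonzero measure $\pi$. By (B1), it is supported on
$$\{(x,y)\in E_1\times E_2:|x-y|=t\}.$$
In particular, this set is nonempty.

By (R2) and (14), for $k\ge l>k_1$ and $U'\in\mathcal D_{n_l}$,
$$\nu_{k,x}(U')\le4A\lambda_l\,r_l^{s-1}.$$
Let $0<\beta<s-1$. Since $n_{l+1}/n_l\to1$, we get $\nu_{k,x}(B)\le C_\beta r^\beta$ for every open disc $B$ of radius $r\ge r_k$. Here $C_\beta$ may depend on $k_1$. Passing to the limit,
$$\pi(O\times B)\le C_\beta r^\beta\mu(O)\tag{16}$$
for all open sets $O$ and all open discs $B$ of radius $r$. By outer regularity, (16) holds for all Borel sets $O$. The same bound holds for $\pi(B\times O)$.

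Add to $\pi$ its image under $(x,y)\mapsto(y,x)$. Let $\eta$ be the common marginal of this symmetric measure, and let $\kappa_x$ be the conditional probability measure of the second coordinate given the first. By (16), $\eta=f\mu$ for some density $f$. Moreover, for $\eta$-almost every $x$ we have $f(x)>0$ and
$$f(x)\kappa_x(B)\le2C_\beta r^\beta$$
for all discs with rational centre and radius, and all rational $\beta\in(0,s-1)$.

By the mass distribution principle, there is a Borel set $V_0\subset E_1\cup E_2$ of full $\eta$-measure such that, for every $x\in V_0$:

* $\kappa_x$ is carried by the circle of radius $t$ about $x$;
* every Borel set of positive $\kappa_x$-measure has Hausdorff dimension at least $s-1$.

Put $V_{n+1}=\{x\in V_n:\kappa_x(V_n)=1\}$. By symmetry, $\int\kappa_x(V_n^c)\,d\eta(x)=\eta(V_n^c)$. So every $V_n$ has full measure, by induction. Thus $V=\bigcap_nV_n$ is nonempty, and $\kappa_x(V)=1$ for every $x\in V$. This is the required set.

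**Trees.** Enumerate the vertices of a countable tree so that each vertex after the first is adjacent to exactly one earlier vertex. Every point of $V$ has infinitely many points of $V$ at distance $t$. We can therefore choose distinct images in $V$, one vertex at a time. ∎

## 7. Proof of Theorem 1

The next lemma is a local form of the classical bound $\dim_HK\ge d(\tau(K))$. Its proof adapts the argument in [PT].

**Lemma 8.** *Let $K$ be a Cantor set of thickness $\tau>0$, and let $0<a<d(\tau)$. Every neighbourhood of a point of $K$ contains a compact set $F\subset K$ with two properties: $F$ can be covered by $O(r^{-a})$ intervals of length $r$ for all $0<r<1$, and $F$ carries a probability measure giving mass $O(r^a)$ to each interval of length $r$.*

*Proof.* Put $d=d(\tau)<1$ and $c=(1+1/\tau)^{-d}$. Let $x\in K$ and $0<r<\frac12\operatorname{diam}K$. We claim that every finite cover of $K\cap[x-r,x+r]$ by closed intervals satisfies
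$$\sum_i|I_i|^d\ge cr^d.\tag{17}$$

Add the points $x\pm r$ as degenerate intervals, and merge intervals that intersect. Then shrink each interval to the convex hull of its intersection with $(K\cap[x-r,x+r])\cup\{x\pm r\}$, discarding empty ones. None of this increases the sum.

Call the first and last intervals *outer* and the others *inner*. The spaces between consecutive intervals lie in gaps of $K$. By the definition of thickness, an inner interval has length at least $\tau$ times that of the shorter of its two adjacent spaces. This remains true after merging consecutive intervals.

In the sum, give outer intervals weight $c$ and inner intervals weight $1$. While at least three intervals remain, merge the two intervals $I,I'$ adjacent to a shortest space $G$. The weighted sum does not increase, for the following reasons.

* If $I$ is outer and $I'$ is inner, then $|G|\le|I'|/\tau$. Hence $c(|I|+|G|+|I'|)^d\le c|I|^d+|I'|^d$.
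* If both are inner, we may assume $|I'|=w|I|$ with $w\le1$. It suffices to know that $1+(1+1/\tau)w\le(1+w^d)^{1/d}$. This holds because the right side is concave in $w$, with equality at $w=0$ and $w=1$.

At the end only outer intervals remain. The one containing $x$ has length at least $r$, which proves (17).

By (17), a maximal $3\beta r$-separated subset of $K\cap[x-r/2,x+r/2]$ has at least $c'\beta^{-d}$ points, where $c'>0$ depends only on $\tau$. Choose $\beta<1/2$ so that $\beta^{-a}$ is an integer not exceeding $c'\beta^{-d}$. Replace $[x-r,x+r]$ by $\beta^{-a}$ intervals of radius $\beta r$ centred at such points, and repeat inside each.

Generation $n$ consists of $\beta^{-an}$ intervals of radius $\beta^nr$, centred in $K$ and separated by at least $\beta^nr$. Their limit set $F$, with equal mass on the intervals of each generation, has both properties. ∎

**Proof of part 1.** Choose $0<a_i<d(\tau(K_i))$ with $s=a_1+a_2>1$. Let $x,y\in K_1\times K_2$. Products of the sets from Lemma 8 give sets $E_1,E_2\subset K_1\times K_2$ satisfying $(\mathrm H_s)$, in arbitrarily small neighbourhoods of $x$ and $y$. Theorem 2 then gives an open interval in $\Delta_\infty(K_1\times K_2)$ arbitrarily close to $|x-y|$. ∎

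**Proof of part 2.** The central Cantor set in $[0,1]$ with contraction ratio $(2+1/\tau)^{-1}$ has thickness $\tau$ and box dimension $d(\tau)$. Choose $\tau_2'>\tau_2$ with $s=d(\tau_1)+d(\tau_2')<1$. Let $C_1,C_2$ be the central Cantor sets of thicknesses $\tau_1,\tau_2'$. Fix $n$ with $3+ns<n$, and put
$$f_w(y)=y+\sum_{i=0}^{n-1}w_iy^i\qquad(w\in\mathbb R^n).$$

Every gap inside a bridge of $C_2$ is less than half as long as the gap defining that bridge. For small $w$, its image under $f_w$ is still the shorter of the two. Hence, for small $w$,
$$\tau(f_w(C_2))\ge\tau_2'\,\frac{\min_{[0,1]}f_w'}{\max_{[0,1]}f_w'}\ge\tau_2.$$

Suppose a circle with centre $(a,b)$ and radius $t$ contains $2n+2$ points of $C_1\times f_w(C_2)$. A horizontal line meets the circle at most twice. So we can select $n$ of these points, $(x_i,f_w(y_i))$, with distinct $y_i$ and with $|x_i-a|<t$. They satisfy
$$f_w(y_i)=b\pm\sqrt{t^2-(x_i-a)^2}\qquad(1\le i\le n).$$

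For each choice of signs, this Vandermonde system determines $w$ as a locally Lipschitz function of
$$\big(a,b,t,(x_i,y_i)_{i\le n}\big)\in\mathbb R^3\times(C_1\times C_2)^n,$$
on the set where the $y_i$ are distinct and $|x_i-a|<t$. The set of such $w$ therefore has Hausdorff dimension at most $3+ns<n$, and so has Lebesgue measure zero. Choose a small $w$ outside it. Then $K_1=C_1$, $K_2=f_w(C_2)$ and $N=2n+2$ have the required properties. ∎
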